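\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\oK}{\overline{\mathcal{K}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title[Quiver Hecke algebras for positive parameters]
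{Canonical bases and quiver Hecke algebras \\ of symmetric type for positive parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quiver Hecke algebra of symmetric type has one nonzero parameter for each edge of the Dynkin diagram. In characteristic zero, its indecomposable projective modules are known to give the canonical basis when the parameters are all equal to $1$ and when they are generic. We prove that they do so for all positive real parameters, in every symmetric Kac--Moody type and for every cyclotomic quotient. The proof uses no perverse sheaves. It rests on Hodge--Riemann relations for complete intersections attached to the chambers of a real hyperplane arrangement. Positivity is the exact condition in the following sense: the conclusion holds for all parameters taken from a finitely generated group of algebraic numbers if and only if the group is Galois conjugate to a group of positive reals.
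\end{abstract}

\maketitle

\section*{Introduction}

Quiver Hecke algebras were introduced by Khovanov and Lauda \cite{KL09,KL11} and by Rouquier \cite{Ro08}. Their projective modules categorify the negative half of a quantum group, and their cyclotomic quotients categorify the integrable highest weight modules \cite{KK12}. The basic problem is to identify the basis given by the indecomposable projective modules. When it is the canonical basis, the characters of all irreducible modules can be computed. For Hecke algebras at complex roots of unity, this is Ariki's theorem \cite{Ar96} on the conjecture of Lascoux, Leclerc and Thibon \cite{LLT96}.

A quiver Hecke algebra is not determined by its Cartan matrix. In symmetric type, it depends on a nonzero scalar $t_a$ for each edge $a$ of the Dynkin diagram, through the polynomials
$$\mathcal{Q}_{i,j}(u,v)=\prod_a(u-t_av).$$
These scalars cannot be normalized away when the diagram has a cycle or a multiple edge. Ariki, Iijima and Park \cite{AIP15} studied the resulting one-parameter family in type $A^{(1)}_\ell$. They showed that the representation type of the level one quotients is constant in the family, although the algebras are not all isomorphic. As for the basis, two general results are known in characteristic zero:
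\begin{itemize}
\item[(i)] it is the canonical basis if all $t_a=1$, by Varagnolo and Vasserot \cite{VV11} and Rouquier \cite{Ro12}, who realize the algebra by Lusztig's perverse sheaves;
\item[(ii)] it is the canonical basis for generic parameters, by Kashiwara \cite{Ka12}.
\end{itemize}
Kashiwara also observed that the conclusion fails for a special parameter in type $A^{(1)}_1$. Recently, Murata \cite{Mu26} found that in affine type $A$ the imaginary strata are governed by an Iwahori--Hecke algebra whose parameter is determined by the $t_a$, and he computed characters in these strata. The result (ii) is deduced from (i) by specialization, and it leaves out an unknown countable union of hypersurfaces. For instance, it does not decide the case $\mathcal{Q}_{0,1}=(u-v)(u-2v)$.

In this paper, we prove that the exceptional set contains no positive point. If all $t_a$ are positive real numbers, then the indecomposable projective modules give the canonical basis, for every symmetric Cartan matrix and every cyclotomic quotient (Theorem \ref{main theorem}). This is our first result. By specialization it covers all parameters with a positive real specialization, so it contains both (i) and (ii). Our second result is a converse (Theorem \ref{converse}). For a finitely generated group $\Gamma$ of algebraic numbers, the conclusion holds for all parameters in $\Gamma$ if and only if $\Gamma$ becomes positive under a real embedding. Corollary \ref{affine A} gives the consequences for the family of \cite{AIP15}.

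The geometric realization in (i) requires $t_a=1$, so we replace it by Hodge theory for explicit algebras. This strategy is that of Elias and Williamson \cite{EW14} for Soergel bimodules, and Proposition \ref{comparison} plays the role of Soergel's Struktursatz \cite{So90}. The main step is Theorem \ref{HR}, which gives the Hodge--Riemann relations for a complete intersection $M_C$ attached to each chamber $C$ of a real hyperplane arrangement. Chambers of this kind come from Webster's weighted quiver Hecke algebras \cite{We19}.

Hard Lefschetz theorems are usually proved by restriction to divisors and induction on dimension \cite{Mc93,dCM05,EW14}. Here we cross walls in both directions and treat all chambers at once. If the theorem failed, the worst failure would define a vector which behaves like the class of a contracted curve. We show that this vector lies in the recession cone of a chamber, and positivity of the parameters then forces it to vanish. Facets on reflection hyperplanes are handled by an algebraic form of the fact that an ample bundle of rank two has ample determinant (Proposition \ref{det}). For other work on projective bundles over abstract Lefschetz algebras, see \cite{LP26,LS26}. The Hodge-theoretic results we quote are the classical Hodge--Riemann relations for some smooth Schubert varieties, and theorems of linear algebra from \cite{KaKa87,CKS87,AHL25}.

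The sections are arranged as follows. \S1 and \S2 contain preliminaries and a description of $e(\nu)R(\beta)e(\nu)$ as an endomorphism algebra. We construct the algebras $M_C$ in \S3 and prove their Hodge--Riemann relations in \S4. The first result is proved in \S5 and the second in \S6. The appendix states the quoted results on Lefschetz modules and derives Lemma \ref{signs} from them.

\section{Preliminaries}

\subsection{Cartan datum and canonical bases}
Let $I=\{0,1,\dots,\ell\}$, and let $\mathsf{A}=(a_{ij})_{i,j\in I}$ be any symmetric generalized Cartan matrix, with simple roots $\alpha_i$, simple coroots $h_i$ and positive root cone $\mathsf{Q}^+$. Let $\Omega$ be the quiver on $I$ with $-a_{ij}$ arrows $a:j\to i$ for each pair $j<i$.

\begin{defn}
A \emph{parameter} over a field $\bk$ is a family $\bt=(t_a)_{a\in\Omega}$ in $\bk^\times$. It is \emph{positive} if some ring homomorphism from the subring $\Z[t_a\mid a\in\Omega]$ of $\bk$ to $\R$ sends every $t_a$ to a positive number.
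\end{defn}

Families of positive real numbers are positive parameters. So are their Galois conjugates, and so are families algebraically independent over $\Q$.

Let $\mathbf{f}$ be Lusztig's $\Z[q,q^{-1}]$-form of the negative half of the quantum group, generated by the divided powers $\theta_i^{(m)}$. It has a bar involution and a bilinear form with $(\theta_i,\theta_i)=(1-q^2)^{-1}$. The canonical basis $\bB$ has the following properties \cite[\S\S14.2--14.4]{Lu93}.
\begin{itemize}
\item[(B1)] $\bB\cup-\bB$ is the set of bar-invariant $b\in\mathbf{f}$ with $(b,b)\in1+q\Z[[q]]$.
\item[(B2)] Each $b\ne1$ in $\bB$ appears with coefficient $1$ in $\theta_i^{(m)}b'$, for some $i\in I$, $m\ge1$ and $b'\in\bB$.
\item[(B3)] For a dominant weight $\Lambda$, the nonzero vectors $bv_\Lambda$, $b\in\bB$, form the canonical basis of the irreducible module $V(\Lambda)$.
\end{itemize}

\subsection{Poincar\'e algebras}
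A \emph{Poincar\'e algebra of dimension $d$} is a finite dimensional commutative graded $\R$-algebra $H=\bigoplus_{p=0}^dH^p$ with a linear form $\int$, vanishing on $H^p$ for $p\neq d$, such that the pairing $\int uv$ is nondegenerate. For $v\in H^p$, we write $|v|=p$ and call $2p-d$ the \emph{weight} of $v$. An element $\eta\in H^1$ is \emph{polarizing} if the following hold for all $m\ge0$.
\begin{itemize}
\item[(HL)] Multiplication by $\eta^m$ is a bijection from weight $-m$ to weight $m$.
\item[(HR)] $(-1)^{|v|}\int v^2\eta^m>0$ for every $v\ne0$ of weight $-m$ with $\eta^{m+1}v=0$.
\end{itemize}
We use some standard facts. Being polarizing is an open condition in continuous families of pairs $(H,\eta)$. A limit of polarizing elements of $H$ which satisfies (HL) is polarizing. If $\eta$ and $\eta'$ are polarizing for $H$ and $H'$, then $\eta\otimes1+1\otimes\eta'$ is polarizing for $H\otimes H'$.

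A connected component of the set of polarizing elements is called a \emph{polarizing cone}. It is an open convex cone, by Theorem \ref{quoted}(1). When $H$ is a quotient of a polynomial ring, we identify a polarizing cone with its inverse image in the space of linear forms.

If $B$ is a Poincar\'e algebra and $\gamma\in B^2$, let $B[\alpha]=B\oplus\alpha B$ be the Poincar\'e algebra defined by $|\alpha|=1$, $\alpha^2=\gamma$ and $\int(g+\alpha g')=\int_Bg'$.

\begin{lemma}\label{small fibre}
If $\kappa$ is polarizing for $B$, then $\kappa+u\alpha$ is polarizing for $B[\alpha]$, for all small $u>0$. The bound on $u$ is locally uniform in continuous families of triples $(B,\gamma,\kappa)$.
\end{lemma}
\begin{proof}
The element $\alpha'=u\alpha$ satisfies $\alpha'^2=u^2\gamma$. Rescale $\int$ by $u^{-1}$. At $u=0$ we obtain $B\otimes\R[\alpha']/(\alpha'^2)$, for which $\kappa+\alpha'$ is polarizing. The assertion follows from openness.
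\end{proof}

\section{Quiver Hecke algebras}

\subsection{Definition and categorification}
For a parameter $\bt$, put $\mathcal{Q}_{i,i}=0$ and
$$\mathcal{Q}_{i,j}(u,v)=\mathcal{Q}_{j,i}(v,u)=\prod_{a:j\to i}(u-t_av)\qquad(j<i).$$
Let $\beta=\sum n_i\alpha_i\in\mathsf{Q}^+$ and $n=\sum n_i$. Let $I^\beta$ be the set of words $\nu\in I^n$ in which $i$ occurs $n_i$ times, and let $s_p$ exchange the places $p$ and $p+1$.

\begin{defn}
The \emph{quiver Hecke algebra} $R(\beta)=R_\bt(\beta)$ is generated by orthogonal idempotents $e(\nu)$, $\nu\in I^\beta$, with sum $1$, by elements $x_1,\dots,x_n$ which commute with each other and with the $e(\nu)$, and by $\psi_1,\dots,\psi_{n-1}$, subject to
\begin{gather*}
\psi_pe(\nu)=e(s_p\nu)\psi_p,\qquad \psi_p\psi_r=\psi_r\psi_p\quad(|p-r|>1),\\
\psi_p^2e(\nu)=\mathcal{Q}_{\nu_p,\nu_{p+1}}(x_p,x_{p+1})e(\nu),\\
(\psi_px_r-x_{s_p(r)}\psi_p)e(\nu)=\delta_{\nu_p,\nu_{p+1}}(\delta_{r,p+1}-\delta_{r,p})e(\nu),\\
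\begin{split}
&(\psi_{p+1}\psi_p\psi_{p+1}-\psi_p\psi_{p+1}\psi_p)e(\nu)\\
&\qquad=\delta_{\nu_p,\nu_{p+2}}
\frac{\mathcal{Q}_{\nu_p,\nu_{p+1}}(x_p,x_{p+1})-\mathcal{Q}_{\nu_p,\nu_{p+1}}(x_{p+2},x_{p+1})}{x_p-x_{p+2}}e(\nu).
\end{split}
\end{gather*}
It is graded by $\deg x_p=2$ and $\deg\psi_pe(\nu)=-a_{\nu_p\nu_{p+1}}$. For a dominant weight $\Lambda$, the \emph{cyclotomic quotient} $R^\Lambda(\beta)$ is obtained by imposing $x_1^{\langle h_{\nu_1},\Lambda\rangle}e(\nu)=0$.
\end{defn}

Over an algebraically closed field, every quiver Hecke algebra of symmetric type has this form, after factoring the polynomials $\mathcal{Q}_{i,j}$ and rescaling the $\psi_pe(\nu)$.

All modules are graded, and $\Hom$ includes maps of all degrees. The anti-involution which fixes the generators gives a duality $P\mapsto P^{\#}$ on finitely generated projective modules. The following hold for every field and every parameter \cite{KL09,KL11,Ro08,KK12}.
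\begin{itemize}
\item[(C1)] Every irreducible module is absolutely irreducible. Every indecomposable projective module has a unique self-dual grading shift.
\item[(C2)] The Grothendieck ring of projective modules over all $R(\beta)$ is $\mathbf{f}$. Here $\theta_i^{(m)}$ is the class of a projective module, $\#$ induces the bar involution, and $([P],[P'])=\dim_q\Hom(P^{\#},P')$.
\item[(C3)] The Grothendieck group of projective modules over all $R^\Lambda(\beta)$ is the integral form of $V(\Lambda)$. The functor $R^\Lambda(\beta)\otimes_{R(\beta)}-$ induces the quotient map $u\mapsto uv_\Lambda$.
\end{itemize}

\begin{defn}
We call $\bt$ \emph{canonical} if the classes of the self-dual indecomposable projective modules over all $R_\bt(\beta)$ form the basis $\bB$.
\end{defn}

By (C1), this property is unchanged by extension of the base field. If $L$ is irreducible with projective cover $P$, then $\dim_qe(\nu)L$ records the multiplicities of the shifts of $P$ in $R(\beta)e(\nu)$. Hence all canonical parameters have the same set of irreducible characters.

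\begin{lemma}\label{criterion}
The parameter $\bt$ is canonical if and only if $\dim_q\End(P)\in1+q\Z[[q]]$ for every indecomposable projective module $P$.
\end{lemma}
\begin{proof}
Necessity follows from (B1) and (C2). Conversely, the condition gives $[P]\in\pm\bB$ for each self-dual indecomposable $P$. Thus the two bases agree up to signs. We determine the signs by induction on $n$. Given $b\in\bB$, choose $i$, $m$ and $b'$ as in (B2). By induction, $\theta_i^{(m)}b'$ is the class of a projective module, so its coefficients in the basis $\{[P]\}$ are nonnegative. As $b$ appears with coefficient $1$, its sign is $+$.
\end{proof}

\subsection{The polynomial representation}\label{polynomial}
Put
\begin{gather*}
S=\bk[x_{i,k}\mid i\in I,\ 1\le k\le n_i],\qquad W=\prod_i\mathfrak{S}_{n_i},\qquad Z=S^W,\\
\Delta=\prod_i\prod_{k<k'}(x_{i,k'}-x_{i,k}),\qquad \Tr(g)=\sum_{w\in W}w(g/\Delta).
\end{gather*}
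We grade $S$ by $\deg x_{i,k}=1$, so degrees in $S$ are half of those in $R(\beta)$. Let $s_{i,k}\in W$ exchange $x_{i,k}$ and $x_{i,k+1}$, and let $\partial_{i,k}=(x_{i,k}-x_{i,k+1})^{-1}(1-s_{i,k})$. Recall that $S$ is free over $Z$, with a homogeneous basis in degrees at most $\deg\Delta$. The pairing $\Tr(gg')$ is perfect over $Z$, and $\End_Z(S)=\bigoplus_{w\in W}S\partial_w$.

In a word $\nu$, we give the $k$-th occurrence of $i$ the label $(i,k)$. We write $(j,l)\prec(i,k)$ if $(j,l)$ stands to the left of $(i,k)$, and define
$$E_\nu=\prod_{j<i,\ (j,l)\prec(i,k)}\mathcal{Q}_{i,j}(x_{i,k},x_{j,l}).$$
The algebra $R(\beta)$ acts faithfully on $\bigoplus_\nu S_\nu$, where each $S_\nu$ is a copy of $S$ \cite[\S3.2]{Ro08}. With our labels, the action is as follows. The idempotent $e(\nu)$ projects onto $S_\nu$. Suppose that the places $p$ and $p+1$ of $\nu$ carry $(i,k)$ and $(j,l)$. Then $x_p$ acts on $S_\nu$ by $x_{i,k}$, and $\psi_p:S_\nu\to S_{s_p\nu}$ is
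\begin{equation}\label{action}
-\partial_{i,k}\ \text{ if }i=j,\qquad \mathrm{id}\ \text{ if }i<j,\qquad \mathcal{Q}_{i,j}(x_{i,k},x_{j,l})\ \text{ if }i>j.
\end{equation}
These formulas show that the action is $Z$-linear and preserves $\bigoplus_\nu E_\nu S_\nu$.

\begin{prop}\label{two lattices}
For $f\in\End_Z(S)$, the following are equivalent.
\begin{itemize}
\item[(1)] $f$ belongs to $e(\nu)R(\beta)e(\nu)$, acting on $S_\nu=S$.
\item[(2)] $f(E_\nu S)\subseteq E_\nu S$.
\item[(3)] There is $f^*\in\End_Z(S)$ with $\Tr(f(g)g'/E_\nu)=\Tr(gf^*(g')/E_\nu)$ for all $g,g'\in S$.
\end{itemize}
\end{prop}
\begin{proof}
The lattices $S$ and $E_\nu S$ are dual to each other under $\Tr(gg'/E_\nu)$, so (2) and (3) are equivalent. We have seen that (1) implies (2).

Each $w\in W$ permutes the letters of $\nu$. Choose a reduced expression of this permutation in $\mathfrak{S}_n$, and let $\psi_w\in e(\nu)R(\beta)e(\nu)$ be the corresponding product. Two letters cross at most once. We move all polynomial factors from \eqref{action} to the left, and obtain $\psi_w=\pm g_w\partial_w$ modulo terms $S\partial_{w'}$ with $w'$ shorter than $w$. Here $g_w$ is the product of $\mathcal{Q}_{i,j}(x_{i,k},x_{j,l})$ over the pairs with $j<i$ such that $(j,l)\prec(i,k)$ and $w^{-1}(i,k)\prec w^{-1}(j,l)$. These are the factors which occur in $E_\nu$ and not in $w(E_\nu)$. Since all $t_a\ne0$, the factors of distinct pairs are coprime. Hence
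$$g_w=E_\nu/\gcd(E_\nu,w(E_\nu)).$$

Now let $f=\sum f_w\partial_w$ satisfy (2), and take $w$ of maximal length with $f_w\ne0$. Then $E_\nu^{-1}fE_\nu$ lies in $\End_Z(S)$, and its coefficient of $\partial_w$ is $f_w\,w(E_\nu)/E_\nu$. Thus $g_w$ divides $f_w$. Subtracting a multiple of $\psi_w$ removes the term $f_w\partial_w$ and changes only shorter terms. Repeating this proves (1).
\end{proof}

\section{The algebras $M_C$}

In \S3 and \S4, we assume that $\bk=\R$ and that all $t_a>0$. We fix $\beta$ and integers $N_i\ge0$, for $i\in I$.

\subsection{Chambers}
Regard the $x_{i,k}$ as coordinates on $\R^n$. Choose pairwise distinct real numbers $\sigma_a$, $a\in\Omega$. The \emph{wall functions} are
\begin{equation}\label{walls}
x_{i,k}-t_ax_{j,l}-\sigma_a\quad(a:j\to i),\qquad\quad x_{i,k}-r\quad(1\le r\le N_i),
\end{equation}
for all possible $k$ and $l$. We call $x_{i,k}$ their \emph{leading variable}. The group $W$ permutes these functions. Their zero sets, the \emph{walls}, are pairwise distinct, and no wall is a reflection hyperplane of $W$.

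A \emph{chamber} is a connected component of the complement of the walls in the region
$$x_{i,1}<x_{i,2}<\cdots<x_{i,n_i}\qquad(i\in I).$$
There are finitely many chambers, and each is an open convex polyhedron. Let $E_C$ be the product of the linear parts of the wall functions which are positive on $C$. Grouping the factors by leading variable, we write
$$E_C=\prod_{i,k}p_{i,k}(x_{i,k}).$$
Here $p_{i,k}(u)$ is monic, of degree $d_{i,k}$ say, and its coefficients involve only the $x_{j,l}$ with $j<i$. Since $x_{i,k}<x_{i,k+1}$ on $C$, the polynomial $p_{i,k}$ divides $p_{i,k+1}$.

Consider a rational function whose denominator is a product of linear parts of wall functions. Expand each $(x_{i,k}-t_ax_{j,l})^{-1}$ in nonnegative powers of $x_{j,l}$, and let $\Res$ denote the coefficient of $\prod x_{i,k}^{-1}$. The functional $\Res$ is $W$-invariant. If we order the variables lexicographically, it is computed by taking the coefficient of $x^{-1}$ in the expansion at $x=\infty$, for each variable $x$ from the last to the first.

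\begin{defn}
For a chamber $C$, we put
$$\int_Cg=\Res\frac{g\Delta}{E_C},\qquad M_C=S\Big/\Big\{g\ \Big|\ \int_Cgg'=0\text{ for all }g'\in S\Big\}.$$
\end{defn}

Let $\pi_{i,k}(u)=\prod_{k'<k}(u-x_{i,k'})$, and let $f_{i,k}(u)$ be the quotient in the Euclidean division of $p_{i,k}(u)$ by $\pi_{i,k}(u)$.

\begin{lemma}\label{tower}
If $d_{i,k}<k$ for some $(i,k)$, then $M_C=0$. Otherwise,
$$M_C=S/\big(f_{i,k}(x_{i,k})\mid i\in I,\ 1\le k\le n_i\big).$$
In this case the monomials $\prod x_{i,k}^{r_{i,k}}$ with $0\le r_{i,k}\le d_{i,k}-k$ form a basis, and $\int_C$ takes the value $1$ on the one of top degree.
\end{lemma}
\begin{proof}
We have $\Delta/E_C=\prod\pi_{i,k}(x_{i,k})/p_{i,k}(x_{i,k})$, and we adjoin the variables in lexicographic order. Let $A$ be the polynomial ring in the variables before $x_{i,k}$, modulo the earlier relations. Assume by induction that the iterated residue formed from the earlier factors gives a nondegenerate pairing on $A$.

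In $A[u]$, the polynomial $\pi_{i,k}$ divides $p_{i,k}$. This is trivial for $k=1$. For $k>1$, we have $p_{i,k-1}=\pi_{i,k-1}f_{i,k-1}$ by induction, $x_{i,k-1}$ is a root of $f_{i,k-1}$, and $p_{i,k-1}$ divides $p_{i,k}$. Hence we may replace $\pi_{i,k}/p_{i,k}$ by $1/f_{i,k}$.

If $(i,k)$ is the first index with $d_{i,k}<k$, then $f_{i,k}=1$ and the residue vanishes. Otherwise $f_{i,k}$ is monic of degree $d_{i,k}-k+1\geq1$. The residue of $g(u)/f_{i,k}(u)$ is then the coefficient of $u^{d_{i,k}-k}$ in the remainder of $g$ modulo $f_{i,k}$. This gives a perfect $A$-valued pairing on $A[u]/(f_{i,k})$, which completes the induction.
\end{proof}

Thus each nonzero $M_C$ is a Poincar\'e algebra of dimension $\deg E_C-\deg\Delta-n$.

\subsection{A polarizing cone of $M_C$}
Let $\K$ be the open convex cone of linear forms
$$\sum c_{i,k}x_{i,k}\qquad\text{with}\quad c_{i,1}>c_{i,2}>\cdots>c_{i,n_i}>0\quad(i\in I).$$
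For a linear form $\xi=\sum c_{i,k}x_{i,k}$ and $\epsilon>0$, put $\xi^\epsilon=\sum\epsilon^ic_{i,k}x_{i,k}$. If $\xi\in\K$, then $\xi^\epsilon\in\K$.

Suppose that $s=s_{i,k}$ permutes the wall functions which are positive on $C$. We then say that $C$ is \emph{$s$-stable}, and put $\alpha=x_{i,k}-x_{i,k+1}$. In this case $\int_Cs(g)=-\int_Cg$, so $\int_C$ vanishes on $S^s$. As $S=S^s\oplus\alpha S^s$, it follows that
\begin{equation}\label{bundle}
M_C=B[\alpha],\qquad\text{where }B=M_C^s\text{ and }\int_Bg=\int_C\alpha g.
\end{equation}

\begin{lemma}\label{start}
If $M_C\ne0$, then $M_C$ has a polarizing cone $\K_C$ with the following properties.
\begin{itemize}
\item[(1)] For each $\xi\in\K$, we have $\xi^\epsilon\in\K_C$ for all small $\epsilon>0$.
\item[(2)] If $C$ is $s$-stable, then there is a polarizing element $\kappa$ of $B=M_C^s$ such that $\kappa+u\alpha\in\K_C$ for all small $u>0$.
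\end{itemize}
\end{lemma}
\begin{proof}
For $\epsilon\ge0$, define $M(\epsilon)$ in the same way as $M_C$, after replacing $t_a$ by $\epsilon^{i-j}t_a$ in each factor of $E_C$ which comes from an arrow $a:j\to i$. Lemma \ref{tower} and its proof apply to $M(\epsilon)$, so these algebras form a continuous family. For $\epsilon>0$, the substitution $x_{i,k}\mapsto\epsilon^{-i}x_{i,k}$ is an isomorphism $M_C\simeq M(\epsilon)$. It sends $\xi^\epsilon$ to $\xi$, and it preserves $\int$ up to a positive factor.

For $\epsilon=0$, we have $p_{i,k}=u^{d_{i,k}}$. Let $\C^1\subset\C^2\subset\cdots$ be the standard flag, and put
$$Y_i=\{V_1\subset\cdots\subset V_{n_i}\mid\dim V_k=k,\ V_k\subseteq\C^{d_{i,k}}\},\qquad Y=\prod_iY_i.$$
The variety $Y_i$ is the tower of projective bundles $\mathbb{P}(\C^{d_{i,k}}/V_{k-1})$. By the projective bundle formula and Lemma \ref{tower}, $M(0)=H^*(Y,\R)$ with its usual integral, where $x_{i,k}=c_1((V_k/V_{k-1})^*)$. The Pl\"ucker embeddings show that every element of $\K$ is a K\"ahler class. It is therefore polarizing, by classical Hodge theory.

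By openness, any given segment in $\K$ consists of polarizing elements of $M(\epsilon)$ when $\epsilon$ is small. Hence the elements $\xi^\epsilon$ in (1) are polarizing for $M_C$, and they all lie in one component. We call it $\K_C$.

Now let $C$ be $s_{i,k}$-stable. Then $d_{i,k}=d_{i,k+1}$, and \eqref{bundle} holds for every $M(\epsilon)$. Forgetting $V_k$ in $Y_i$ makes $Y$ a $\mathbb{P}^1$-bundle over a smooth projective variety $Y'$. We have $M(0)^s=H^*(Y',\R)$, with twice the usual integral. Choose a linear form $\kappa_0$ with $c_{i,k}=c_{i,k+1}$ which satisfies all the other inequalities defining $\K$. It is a K\"ahler class on $Y'$, so it is polarizing for $M(\epsilon)^s$ when $\epsilon$ is small.

Fix $u_0>0$ such that $\kappa_0+u\alpha\in\K$ for $0<u\le u_0$. By Lemma \ref{small fibre}, there is $u_1\in(0,u_0)$ such that $\kappa_0+u\alpha$ is polarizing for $M(\epsilon)$ for $0<u\le u_1$ and all small $\epsilon$. By compactness, the same holds for $u_1\le u\le u_0$. So, for small $\epsilon$, the elements $(\kappa_0+u\alpha)^\epsilon$ with $0<u\le u_0$ form a path of polarizing elements of $M_C$ which ends in $\K_C$. We may take $\kappa=\kappa_0^\epsilon$.
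\end{proof}

\section{Hodge--Riemann relations for $M_C$}

\subsection{The boundary of a polarizing cone}\label{boundary}
Let $\K_H$ be a polarizing cone of a Poincar\'e algebra $H$, and let $\omega\in\oK_H$. Decompose $H$ into cyclic graded $\R[\omega]$-modules, which we call \emph{strings}. The \emph{center} of a string is the mean of its lowest and highest weights. By duality, the multiset of centers is symmetric about $0$. We denote the largest center by $\df(H,\omega)$. It is $0$ exactly when $\omega$ satisfies (HL), that is, exactly when $\omega\in\K_H$.

We say that $v\in H$ has \emph{type $(c,m)$} if it is homogeneous of weight $-c-m$ and $\omega^{m+1}v=0$. The generator of a string of center $-c$ and dimension $m+1$ has this type. The next lemma is proved in the appendix.

\begin{lemma}\label{signs}
Let $v$ have type $(c,m)$, where $c,m\ge0$, and let $\eta\in\K_H$.
\begin{itemize}
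\item[(1)] If $c\ge\df(H,\omega)-1$, then $(-1)^{|v|}\int v^2\omega^m\eta^c\ge0$.
\item[(2)] If $c=\df(H,\omega)$ and $v\ne0$, then this inequality is strict. Moreover,
$$(-1)^{|v|}\int v^2\omega^m\eta_1\cdots\eta_c\ge0\qquad\text{for all }\eta_1,\dots,\eta_c\in\oK_H.$$
\end{itemize}
\end{lemma}

\subsection{Bundles of rank two}

\begin{prop}\label{det}
Let $\K_B$ and $\K_M$ be polarizing cones of $B$ and $M=B[\alpha]$. Suppose that there is $\kappa\in\K_B$ with $\kappa+u\alpha\in\K_M$ for all small $u>0$. Then
\begin{itemize}
\item[(1)] $\K_B\subseteq\oK_M$;
\item[(2)] if $\omega\in B^1$, $b>0$ and $\omega+b\alpha\in\K_M$, then $\omega\in\K_B$.
\end{itemize}
\end{prop}
\begin{proof}
(1) Let $\kappa'\in\K_B$. By Lemma \ref{small fibre}, the segment from $\kappa+u\alpha$ to $\kappa'+u\alpha$ consists of polarizing elements when $u>0$ is small. So it lies in $\K_M$, and we let $u\to0$.

(2) Suppose that $\omega\notin\K_B$. After adding a nonnegative multiple of $\kappa$ to $\omega$, we may assume that $\omega$ lies on the boundary of $\K_B$. By (1), the element $\zeta=\omega+b\alpha$ still lies in $\K_M$, and $\omega\in\oK_M$.

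Put $c=\df(B,\omega)\ge1$, and choose a nonzero $v\in B$ of type $(c,m)$. The strings of $M=B\oplus\alpha B$ are those of $B$ with the centers shifted by $\pm1$. Hence $\df(M,\omega)=c+1$, and $v$ has type $(c+1,m)$ in $M$.

Write $\zeta=\zeta'+u\kappa$ with $u>0$ and $\zeta'\in\K_M$. We apply Lemma \ref{signs}(2), first to $M$ and then to $B$:
\begin{align*}
(-1)^{|v|}\int_Mv^2\omega^m\kappa^{c-1}\zeta^2
&\ge u(-1)^{|v|}\int_Mv^2\omega^m\kappa^c\zeta\\
&=ub(-1)^{|v|}\int_Bv^2\omega^m\kappa^c>0.
\end{align*}
On the other hand, $\zeta^2=(\omega^2+b^2\gamma)+2b\omega\alpha$. So the left hand side is a multiple of $\int_Bv^2\omega^{m+1}\kappa^{c-1}=0$. This is a contradiction.
\end{proof}

\subsection{The Hodge--Riemann relations}

\begin{thm}\label{HR}
Suppose that all $t_a>0$. If $C$ is a chamber with $M_C\ne0$, then every element of $\K$ is polarizing for $M_C$.
\end{thm}
\begin{proof}
Let $\K_*$ be the intersection of the cones $\K_C$, over all chambers with $M_C\ne0$. It is open and convex. By Lemma \ref{start}(1), there is $\eta\in\K\cap\K_*$. Suppose that $\K\not\subseteq\K_*$. Moving from $\eta$ along a segment in $\K$, we find $\omega\in\K$ which lies in every $\oK_C$ but not in every $\K_C$.

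Let $c\ge1$ be the maximum of $\df(M_C,\omega)$ over these chambers. Fix a chamber $C$ which attains it, and a nonzero $v\in M_C$ of type $(c,m)$. Define a point $y\in\R^n$ by
\begin{equation}\label{curve}
\xi(y)=(-1)^{|v|}\int_Cv^2\omega^m\eta^{c-1}\xi\qquad\text{for all linear forms }\xi.
\end{equation}
Since $\omega^{m+1}v=0$, and by Lemma \ref{signs}(2), we have
\begin{equation}\label{properties}
\omega(y)=0,\qquad\eta(y)>0,\qquad\xi(y)\ge0\ \text{ for all }\xi\in\oK_C.
\end{equation}

We claim that $C+\R_{\ge0}y\subseteq C$. It suffices to show, for each facet of $\overline{C}$, that the linear part of the inequality defining the facet holds at $y$. There are three cases.

\smallskip
\emph{Case 1: the facet lies on the wall of a function which is positive on $C$.} Let $\varphi$ be the linear part of the function, and let $C'$ be the chamber on the other side. Then $E_C=\varphi E_{C'}$, so $\int_{C'}g=\int_C\varphi g$. If $M_{C'}=0$, then $\varphi(y)=0$. Otherwise $M_{C'}$ is a quotient of $M_C$, of dimension one less, and the image of $v$ has type $(c-1,m)$. As $\df(M_{C'},\omega)\le c$, Lemma \ref{signs}(1) gives
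$$\varphi(y)=(-1)^{|v|}\int_{C'}v^2\omega^m\eta^{c-1}\ge0.$$

\smallskip
\emph{Case 2: the facet lies on the wall of a function which is negative on $C$.} With the same notation, we now have $\int_Cg=\int_{C'}\varphi g$. So $M_{C'}$ is nonzero, of dimension one more, and multiplication by $\varphi$ is a well defined $S$-linear map $M_C\to M_{C'}$. The element $\varphi v$ has degree $|v|+1$ and type $(c-1,m)$. Lemma \ref{signs}(1) gives
$$-\varphi(y)=(-1)^{|v|+1}\int_{C'}(\varphi v)^2\omega^m\eta^{c-1}\ge0.$$

\smallskip
\emph{Case 3: the facet lies on the hyperplane $\alpha=x_{i,k}-x_{i,k+1}=0$.} A general point of the facet is fixed by $s=s_{i,k}$ and lies on no wall. Hence $C$ is $s$-stable, and $M_C=B[\alpha]$ by \eqref{bundle}. Every $\xi\in\K$ has the form $\xi_0+b\alpha$ with $s\xi_0=\xi_0$ and $b>0$. By Lemma \ref{start}(2) and Proposition \ref{det}, we have $\xi_0\in\oK_C$ whenever $\xi\in\K\cap\K_C$. We apply this to $\xi=\omega+u\eta$ and let $u\to0^+$. Thus $\omega=\omega_0+b\alpha$, with $\omega_0\in\oK_C$ and $b>0$. Now \eqref{properties} gives
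$$b\,\alpha(y)=-\omega_0(y)\le0.$$
This is the required inequality, because $\alpha<0$ on $C$.

\smallskip
The claim is proved. It implies that, for every wall function which is positive on $C$, the linear part is nonnegative at $y$. Since $M_C\ne0$, Lemma \ref{tower} gives $d_{i,k}\ge1$ for all $(i,k)$. So, for each $(i,k)$, either $x_{i,k}(y)\ge0$, or $x_{i,k}(y)\ge t_ax_{j,l}(y)$ for some $a:j\to i$ and some $l$. As $t_a>0$ and $j<i$, induction on $i$ shows that all coordinates of $y$ are nonnegative.

All coefficients of $\omega\in\K$ are positive, and $\omega(y)=0$. Hence $y=0$, which contradicts $\eta(y)>0$.
\end{proof}

\section{Canonical bases}

\subsection{The modules $M_\nu$}
We continue to assume that $\bk=\R$ and that all $t_a>0$. Let $E\in Z$ be the product of all $\mathcal{Q}_{i,j}(x_{i,k},x_{j,l})$ with $j<i$, and let $X=\prod x_{i,k}$. Fix an integer
$$N>n+\deg E+2\deg\Delta,$$
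and take $N_i=N$ for all $i$.

Given $\nu\in I^\beta$, consider the point whose coordinate $x_{i,k}$ is $T^p$, where $p$ is the place of $(i,k)$ in $\nu$. For large $T$, this point lies in a chamber $C$ with $E_C=X^NE_\nu$. We put $M_\nu=M_C$. Averaging over $W$, we obtain
\begin{equation}\label{average}
\int_Cg=\frac1{|W|}\Res\big(\Delta^2X^{-N}\Tr(g/E_\nu)\big).
\end{equation}
By Proposition \ref{two lattices}(3), each $f\in e(\nu)R(\beta)e(\nu)$ has an adjoint with respect to $\int_Cgg'$. So $f$ preserves the radical of this pairing, and it acts on $M_\nu$.

\begin{prop}\label{comparison}
The homomorphism $e(\nu)R(\beta)e(\nu)\to\End_Z(M_\nu)$ is bijective in degrees $\le0$.
\end{prop}
\begin{proof}
The relations in Lemma \ref{tower} have degree greater than $N-n$. So $S\to M_\nu$ is bijective in degrees at most $\deg\Delta$. These degrees contain a homogeneous $Z$-basis of $S$. Hence each homogeneous $f\in\End_Z(M_\nu)$ of degree $\le0$ lifts to a unique $\hat f\in\End_Z(S)$ of the same degree. The uniqueness proves injectivity.

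For surjectivity, let $f'$ be the adjoint of $f$ on $M_\nu$. It is $Z$-linear and has the same degree as $f$, so it also has a lift $\hat f'$. For two elements $g,g'$ of the $Z$-basis, put
$$h=\hat f(g)g'-g\hat f'(g'),\qquad u=\Tr(hE/E_\nu)=E\Tr(h/E_\nu)\in Z.$$
By adjointness, $\int_CzEh=0$ for all $z\in Z$. By \eqref{average}, this reads
$$\Res\big(X^{-N}\cdot\Delta z\cdot\Delta u\big)=0\qquad(z\in Z).$$
The pairing $\Res(X^{-N}g_1g_2)$ on $S$ is $W$-invariant, and its radical is the ideal generated by the $x_{i,k}^N$. The polynomial $\Delta u$ is anti-invariant and orthogonal to all anti-invariants, so it lies in this radical. Its degree is at most $\deg E+2\deg\Delta<N$. Hence $u=0$.

Thus $\Tr(h/E_\nu)=0$ for all $g$ and $g'$ in the basis. By $Z$-bilinearity, $\hat f$ satisfies Proposition \ref{two lattices}(3), and so $\hat f\in e(\nu)R(\beta)e(\nu)$.
\end{proof}

The algebra $Z$ is in general not generated by linear forms. In order to apply Theorem \ref{quoted}(2), we extend scalars to a second copy $S'=\R[x'_{i,k}]$ of $S$.

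\begin{prop}\label{End}
Let $U$ be an indecomposable direct summand of the graded $Z$-module $M_\nu$. Then $\End_Z(U)$ vanishes in negative degrees, and its degree zero part is a division algebra.
\end{prop}
\begin{proof}
Enlarge $\Omega$ by new vertices $i'$, for $i\in I$, placed after all the old ones, and by arrows $i\to i'$ with parameter $1$. Put $n_{i'}=n_i$ and $N_{i'}=0$, and write $x'_{i,k}$ for $x_{i',k}$. Take a point of $C$, and give the new coordinates large increasing values. This defines a chamber $\widetilde C$ for the enlarged quiver. The old polynomials $p_{i,k}$ are unchanged, and $p_{i',k}(u)=\prod_l(u-x_{i,l})$. The new relations in Lemma \ref{tower} say precisely that $\prod_k(u-x'_{i,k})=\prod_l(u-x_{i,l})$. Therefore
$$M_{\widetilde C}=S'\otimes_ZM_\nu.$$
The algebra $S'$ is generated by the linear forms $x'_{i,1}+\cdots+x'_{i,k}$. By Theorem \ref{HR} for the enlarged quiver, they lie in the closure of a polarizing cone of $M_{\widetilde C}$.

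Put $\widetilde U=S'\otimes_ZU$, a direct summand of $M_{\widetilde C}$ over $S'$. As $S'$ is free over $Z$, we have
$$\End_{S'}(\widetilde U)=S'\otimes_Z\End_Z(U).$$
The augmentation ideal $S'_+$ generates a nilpotent ideal of this algebra, and the quotient is $\End_Z(U)/Z_+\End_Z(U)$. The degree zero part of the quotient is a local ring, because $U$ is indecomposable. Hence $\widetilde U$ is indecomposable as a graded $S'$-module.

By Theorem \ref{quoted}(2), $\End_{S'}(\widetilde U)$ vanishes in negative degrees and is a division algebra in degree zero. The same holds for its graded subalgebra $\End_Z(U)$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main theorem}
Let $\mathsf{A}$ be a symmetric generalized Cartan matrix, and let $\bt$ be a positive parameter over a field $\bk$, for example a family of positive real numbers.
\begin{itemize}
\item[(1)] The classes of the self-dual indecomposable projective $R_\bt(\beta)$-modules, for $\beta\in\mathsf{Q}^+$, form the canonical basis $\bB$.
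\item[(2)] For every dominant weight $\Lambda$, the classes of the self-dual indecomposable projective $R^\Lambda_\bt(\beta)$-modules form the canonical basis of $V(\Lambda)$.
\end{itemize}
In particular, the self-dual irreducible modules give the dual canonical basis, and their graded characters do not depend on the positive parameter $\bt$.
\end{thm}
\begin{proof}
(1) Suppose first that $\bk=\R$ and that all $t_a>0$. Up to shift, an indecomposable projective module is $R(\beta)e$, for a primitive idempotent $e$ of degree zero in some $e(\nu)R(\beta)e(\nu)$. By Proposition \ref{comparison}, $U=eM_\nu$ is an indecomposable graded $Z$-module, and $eR(\beta)e$ agrees with $\End_Z(U)$ in degrees $\le0$. By Proposition \ref{End}, $eR(\beta)e$ vanishes in negative degrees and is a division algebra in degree zero. This division algebra is $\R$, by (C1). So $\bt$ is canonical, by Lemma \ref{criterion}.

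In general, $\bk$ has characteristic zero. Let $O=\Q[t_a^{\pm1}\mid a\in\Omega]\subseteq\bk$, and let $\mathfrak{p}$ be the kernel of a homomorphism $O\to\R$ which is positive on the $t_a$. The residue field of $\mathfrak{p}$ embeds in $\R$, so the image of $\bt$ in this field is canonical. If $\mathfrak{p}=0$, we are done. Otherwise, choose a discrete valuation ring of the fraction field of $O$ which dominates $O_{\mathfrak{p}}$, and let $\widehat O$ be its completion.

The homogeneous components of $R(\beta)$ over $\widehat O$ are free of finite rank \cite[\S3.2]{Ro08}. So a decomposition of $e(\nu)$ into primitive orthogonal idempotents of degree zero lifts from the residue field of $\widehat O$ to $\widehat O$. For each lifted idempotent $e$, the graded rank of $eR(\beta)e$ lies in $1+q\Z[[q]]$. Over the fraction field of $\widehat O$, these idempotents are therefore primitive, and Lemma \ref{criterion} applies. Hence $\bt$ is canonical over this field, and so over $\bk$.

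(2) The indecomposable projective $R^\Lambda(\beta)$-modules are the nonzero modules $R^\Lambda(\beta)\otimes_{R(\beta)}P$, where $P$ is indecomposable projective. Now use (1), (C3) and (B3).
\end{proof}

\section{Parameters which are not positive}

In this section, $\bk=\C$.

\subsection{An irreducible module}
Let $\overline S=S/Z_+S$ be the coinvariant algebra. By \S\ref{polynomial},
$$L=\bigoplus_{\nu\in I^\beta}E_\nu\overline S$$
is an $R(\beta)$-module.

\begin{lemma}\label{test}
If $\bt$ is canonical, then $\dim E_\nu\overline S$ is the same for $\bt$ as for the parameter with all $t_a=1$.
\end{lemma}
\begin{proof}
Let $\nu^0\in I^\beta$ be the weakly decreasing word. Then $E_{\nu^0}=1$, and $e(\nu^0)R(\beta)e(\nu^0)=\End_Z(S)$ by Proposition \ref{two lattices}. Up to shift, the only irreducible graded module over this algebra is $\overline S=e(\nu^0)L$.

By \eqref{action}, the shortest sequence of crossings from $\nu^0$ to $\nu$ acts by multiplication by $E_\nu$, and the reverse sequence acts by the inclusion $E_\nu\overline S\subseteq\overline S$. So $L$ is generated by $e(\nu^0)L$, and every nonzero submodule meets $e(\nu^0)L$. Hence $L$ is irreducible. Up to shift, it is the only irreducible module which is not killed by $e(\nu^0)$.

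The parameter with all $t_a=1$ is canonical by Theorem \ref{main theorem}, and canonical parameters have the same irreducible characters. So $\dim e(\nu)L$ is the same for both.
\end{proof}

\subsection{Groups of parameters}

\begin{thm}\label{converse}
Let $\Gamma\subset\C^\times$ be a finitely generated group of algebraic numbers. The following are equivalent.
\begin{itemize}
\item[(1)] For every symmetric Cartan matrix, every parameter with all $t_a\in\Gamma$ is canonical.
\item[(2)] No nonempty finite sum of elements of $\Gamma$ is zero.
\item[(3)] Some embedding $\Q(\Gamma)\to\R$ sends $\Gamma$ into $\R_{>0}$.
\end{itemize}
\end{thm}
\begin{proof}
Theorem \ref{main theorem} shows that (3) implies (1).

Assume (1), and let $t_1,\dots,t_m\in\Gamma$. Take $I=\{0,1\}$, with $m$ arrows $0\to1$ which carry these parameters. Let $\beta=2\alpha_0+m\alpha_1$ and $\nu=(1^{m-1},0,1,0)$. In $\overline S$, we have $x_{0,1}^2=x_{1,m}^m=0$ and $x_{0,1}x_{1,m}^{m-1}\ne0$. Hence
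$$E_\nu=\prod_{a=1}^m(x_{1,m}-t_ax_{0,1})=-(t_1+\cdots+t_m)\,x_{0,1}x_{1,m}^{m-1}\quad\text{in }\overline S.$$
This element is nonzero when all $t_a=1$. By Lemma \ref{test}, $t_1+\cdots+t_m\ne0$. This proves (2).

Assume (2). The number field $K=\Q(\Gamma)$ is spanned by $\Gamma$ over $\Q$. Let $\Sigma\subseteq K\otimes_\Q\R$ be the convex cone generated by $\Gamma$. If $-1\in\Sigma$, then $-1$ is also a nonnegative rational combination of elements of $\Gamma$, which contradicts (2). So $\Sigma$ is a proper convex cone which spans the space. Its dual cone is therefore nonzero, closed and pointed, and $\Gamma$ preserves it.

By the Perron--Frobenius theorem, a generator of $\Gamma$ has an eigenvector in the dual cone. The intersection of the dual cone with this eigenspace is preserved by the other generators. Repeating the argument, we find a nonzero linear form $\phi$ with $\phi(gz)=\chi(g)\phi(z)$ for all $g\in\Gamma$ and $z\in K$, where $\chi(g)>0$. As $\Gamma$ spans $K$, we have $\phi(1)\ne0$, and $\phi/\phi(1)$ is a ring homomorphism $K\to\R$ which extends $\chi$. This proves (3).
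\end{proof}

\subsection{The type $A^{(1)}_\ell$}
In this type, \cite{AIP15} uses the polynomials $\mathcal{Q}_{0,1}=u^2+\lambda uv+v^2$ if $\ell=1$, and $\mathcal{Q}_{i,i+1}=u+v$, $\mathcal{Q}_{\ell,0}=u+\lambda v$ with $\lambda\ne0$ if $\ell\ge2$. After rescaling the generators, this is our algebra with parameter $t$ on one arrow $0\to\ell$ and parameter $1$ on the other arrows, where
$$t+t^{-1}=\lambda^2-2\quad(\ell=1),\qquad\qquad t=(-1)^{\ell+1}\lambda\quad(\ell\ge2).$$
For $t=1$, the cyclotomic quotients are the blocks of cyclotomic Hecke algebras at a primitive $(\ell+1)$-th root of unity \cite{BK09}.

\begin{cor}\label{affine A}
Let $\mathsf{A}$ be of type $A^{(1)}_\ell$, where $\ell\ge1$.
\begin{itemize}
\item[(1)] If $t$ is transcendental, or has a positive real Galois conjugate, then it is canonical. In particular, for every $\Lambda$ and $\beta$, the irreducible $R^\Lambda(\beta)$-modules have the same graded characters as those of the corresponding block of a cyclotomic Hecke algebra.
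\item[(2)] If $t$ is a root of unity of order $m\ge2$, then it is not canonical.
\end{itemize}
\end{cor}
\begin{proof}
(1) is a case of Theorem \ref{main theorem}. For (2), take $n_i=m$ for all $i$, and
$$\nu=(\ell,\dots,1,0,\ell^{m-1},\dots,1^{m-1},0^{m-1}).$$
The elements $z_i=x_{i,1}$ generate the subalgebra $\C[z_0,\dots,z_\ell]/(z_0^m,\dots,z_\ell^m)$ of $\overline S$. Put $h(u,v)=\sum_{p=0}^{m-1}u^pv^{m-1-p}$. Since $\prod_k(u-x_{i,k})=u^m$ over $\overline S$, we have $\prod_{k\ge2}(u-x_{i,k})=h(u,z_i)$. Hence, in $\overline S$,
$$E_\nu=\pm h(tz_0,z_\ell)\prod_{i=0}^{\ell-1}h(z_i,z_{i+1})=\pm(1+t+\cdots+t^{m-1})\prod_{i=0}^\ell z_i^{m-1}.$$
This vanishes at the given $t$ but not at $t=1$, so Lemma \ref{test} applies.
\end{proof}

\begin{Rmk}
Part (2) agrees with what the Iwahori--Hecke algebra in \cite{Mu26} suggests. Theorem \ref{converse} lets the Cartan matrix vary, and we do not determine all canonical parameters for a fixed Cartan matrix. In type $A^{(1)}_\ell$, the values of $t$ left undecided are the algebraic numbers which have no positive conjugate and are not roots of unity.
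\end{Rmk}

\section{Appendix}

Here we state the results on Lefschetz modules which were used above. They originate in the asymptotic theory of variations of Hodge structure, and we follow the algebraic treatment of Amini, Huh and Larson \cite{AHL25}.

\subsection{Lefschetz modules}
Let $H$ be a Poincar\'e algebra of dimension $d$, and let $\K_H\subseteq H^1$ be a nonempty open convex cone. Let $M$ be a finite dimensional nonnegatively graded $H$-module, with an invariant nondegenerate symmetric form which pairs $M^p$ with $M^{d'-p}$. We give $M^p$ the weight $2p-d'$. Then $M$ is a \emph{Lefschetz module of degree $d'$} if every $\eta\in\K_H$ satisfies (HL) and (HR), with $\langle v,\eta^mv\rangle$ in place of $\int v^2\eta^m$.

Let $\omega\in H^1$, and let $P_r$ be the sum of the strings of center at most $r$, as in \S\ref{boundary}. The filtration $P$ does not depend on the decomposition into strings. It satisfies $\omega P_r\subseteq P_r$ and $H^1P_r\subseteq P_{r+2}$, and $\int uv$ induces a pairing of $\Gr_r=P_r/P_{r-1}$ with $\Gr_{-r}$. For $m\ge0$, put
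$$\Prim_m=\bigoplus_r\{u\in\Gr_r\mid u\text{ has weight }r-m\text{ in }H,\ \omega^{m+1}u=0\}.$$
We grade it by the degree in $H$, let $H^1$ act through the induced maps $\Gr_r\to\Gr_{r+2}$, and give it the form induced by $\int uv\omega^m$.

\begin{thm}\label{quoted}
Let $\K_H$ be a polarizing cone of a Poincar\'e algebra $H$ of dimension $d$.
\begin{itemize}
\item[(1)] {\rm\cite[Prop.~1.2.2]{KaKa87}} The cone $\K_H$ is convex.
\item[(2)] {\rm\cite[Thm.~1.2]{AHL25}} Let $B$ be the subalgebra generated by a subset of $\oK_H$, and let $U$ be an indecomposable direct summand of the graded $B$-module $H$. Then $\End_B(U)$ vanishes in negative degrees, and its degree zero part is a division algebra.
\item[(3)] {\rm\cite[Cor.~1.11]{AHL25}} If $\omega\in\oK_H$, then $\Prim_m$ is a Lefschetz module of degree $d-m$. In particular, its summand in $\Gr_r$ has weight $r$.
\item[(4)] {\rm\cite[Lem.~1.16]{CKS87}, \cite[Thm.~3.2]{Ca08}} If $M$ is a Lefschetz module of degree $d'$ and $\eta\in\K_H$, then $M/\ker\eta$, with the form $\langle u,\eta v\rangle$, is a Lefschetz module of degree $d'-1$.
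\end{itemize}
\end{thm}

\subsection{Proof of Lemma \ref{signs}}
Let $v$ have type $(c,m)$. A string in which $v$ has a nonzero component has lowest weight at most $-c-m$ and highest weight at most $-c+m$. So $v\in P_{-c}$. Its image $\bar v\in\Gr_{-c}$ is an element of weight $-c$ in the Lefschetz module $\Prim_m$, and
$$\langle\bar v,\eta_1\cdots\eta_c\bar v\rangle=\int v^2\omega^m\eta_1\cdots\eta_c\qquad(\eta_1,\dots,\eta_c\in H^1).$$

(1) If $c\ge\df(H,\omega)-1$, then $\Gr_{c+2}=0$. Hence $\eta^{c+1}\bar v=0$, and the inequality follows from (HR) for $\Prim_m$.

(2) If $c=\df(H,\omega)$, then $P_{-c-1}=0$. So $v\ne0$ implies $\bar v\ne0$, and the inequality in (1) is strict. Moreover, all weights of $\Prim_m$ lie between $-c$ and $c$. Let $\eta_1,\dots,\eta_c\in\K_H$, and apply Theorem \ref{quoted}(4) to each of them in turn. The resulting Lefschetz module has no negative weights, so it is concentrated in weight $0$. Its Hodge--Riemann relation gives
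$$(-1)^{|v|}\langle\bar v,\eta_1\cdots\eta_c\bar v\rangle\ge0.$$
By continuity, this holds for all $\eta_1,\dots,\eta_c\in\oK_H$. \qed

\end{document}
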